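\documentclass{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\et}{\tilde e}
\newcommand{\ft}{\tilde f}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Kirillov--Reshetikhin crystals]{Kirillov--Reshetikhin crystals
$B^{r,s}$:\\ existence, perfectness and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Kirillov--Reshetikhin module has a crystal basis, and
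that this crystal is perfect exactly when Hatayama et al.\ predicted. The
proof is uniform in all affine types other than $A_{2n}^{(2)}$, and it settles
the exceptional cases that remained open. In the same types we show that the
crystal is the only connected regular crystal with its character, and that
every absolutely simple finite-dimensional module with a crystal basis is a
tensor product of Kirillov--Reshetikhin modules.
\end{abstract}

\maketitle

\section{Introduction}

Kashiwara's crystal bases~\cite{K91} turn many questions on modules over
quantum groups into questions on colored graphs. Integrable highest weight
modules always have a crystal basis. Finite-dimensional modules over a quantum
affine algebra $U_q'(\g)$ usually do not, although theirs are the crystals
needed for solvable lattice models. Hatayama et al.~\cite{HKOTY,HKOTT}
conjectured that the Kirillov--Reshetikhin (KR) module $W^{r,s}$ has a crystal
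basis $B^{r,s}$, and that $B^{r,s}$ is perfect if and only if $c_r$ divides $s$.
Here $c_r=1$, except that $c_r=2$ for the short roots of $B_n^{(1)}$,
$C_n^{(1)}$, $F_4^{(1)}$ and $c_r=3$ for the short root of $G_2^{(1)}$.

Existence was proved for type $A_n^{(1)}$ and some further families
in~\cite{KMN2}, and for $s=1$ in~\cite{K02}. Schilling and
Sternberg~\cite{SS} determined $B^{2,s}$ in type $D_n^{(1)}$, assuming that it
exists, is perfect, and has the expected classical decomposition and energy
function. For nonexceptional types, existence was then proved in~\cite{O,OS}
and perfectness in~\cite{FOS}. For exceptional types, existence is known for
$G_2^{(1)}$ and $D_4^{(3)}$~\cite{Nao}, for multiplicity free
nodes~\cite{BS}, and for near adjoint nodes~\cite{NS}. These proofs check a
criterion of~\cite{KMN2} case by case and produce a pseudobase, that is, a
crystal basis up to signs. They leave open two nodes of $E_7^{(1)}$, five nodes
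of $E_8^{(1)}$, and one node each of $F_4^{(1)}$ and $E_6^{(2)}$. Perfectness in
exceptional types is known only for particular families, such as those
of~\cite{Hi}. See~\cite{JS} for a recent account of both problems.

Throughout the paper $\g$ is of any affine type other than $A_{2n}^{(2)}$. That
type is nonexceptional and is treated in~\cite{OS,FOS}. Our main result is the
following.

\begin{theorem}\label{thm:main}
For all $r$ and $s$, the module $W^{r,s}$ has a polarization and a crystal
basis. Its crystal $B^{r,s}$ is simple and has level $\lceil s/c_r\rceil$. It is
perfect if and only if $c_r$ divides $s$.
\end{theorem}

Earlier uniqueness theorems, such as those of~\cite{SS,FSS}, assume
perfectness or consequences of it. For connected regular crystals no such
assumption is needed.

\begin{theorem}\label{thm:unique}
A connected regular $U_q'(\g)$-crystal with the same classical decomposition
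as $W^{r,s}$ is isomorphic to $B^{r,s}$.
\end{theorem}

Kashiwara~\cite[Introduction]{K05} stated the expectation that every simple
finite-dimensional module with a crystal basis and a global basis is a tensor
product of KR modules. We prove this under a weaker hypothesis.

\begin{theorem}\label{thm:converse}
Let $M$ be an absolutely simple finite-dimensional $U_q'(\g)$-module with a
crystal lattice. After extension of scalars, $M$ is a tensor product
$W^{r_1,s_1}_{a_1}\otimes\dots\otimes W^{r_m,s_m}_{a_m}$ of KR modules with
spectral parameters.
\end{theorem}

We first show that the bilinear form on $W^{r,s}$ is positive, by deforming
$W^{r,s}\otimes W^{r,s}$ until $W^{r,s+1}\otimes W^{r,s-1}$ appears as a
composition factor. This adapts Tadi\'c's argument for the unitarity of Speh
representations of $GL_n$ by ends of complementary series~\cite{T,Ba}. The same
deformation bounds the eigenvalues of a braid group operator, and this bound
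replaces the case-by-case estimates. Signs, perfectness and uniqueness are then
reduced to the edges of the weight polytope. The weights used in this reduction
are modeled on the vertices of Mirkovi\'c--Vilonen polytopes~\cite{Kam}.

Section~\ref{sec:review} fixes notation and lists the results we quote. The
polarization is obtained in section~\ref{sec:pol} and a pseudobase in
section~\ref{sec:pseudo}. Section~\ref{sec:edges} contains the reduction to
edges and removes the signs. Section~\ref{sec:perfect} completes the proof of
Theorem~\ref{thm:main} and proves Theorem~\ref{thm:unique}.
Theorem~\ref{thm:converse} is proved in section~\ref{sec:converse}, and
section~\ref{sec:disc} lists open problems.

\section{Review of quantum affine algebras and crystals}\label{sec:review}

\subsection{Dynkin data}
Let $I=\{0,\dots,n\}$ index the Dynkin diagram and put $J=I\setminus\{0\}$.
We write $\al_i,h_i,\La_i$ for the simple roots, simple coroots and fundamental
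weights, $\delta=\sum a_i\al_i$ for the null root, $c=\sum a_i^\vee h_i$ for the
central element, and $W$ for the Weyl group. Weights are taken modulo $\delta$
unless stated otherwise. The weights of level zero span a Euclidean space $V$.
It contains the finite root system $\Delta_0$, with Weyl group $W_0$ and
fundamental weights $\varpi_j$, and $W$ acts on it through $W_0$.

A real root $\beta$ has an image $\bar\beta\in\Delta_0$. The real roots over
$\al\in\Delta_0$ are $\al+kd_\al\delta$ for $k\in\Z$, with coroots
$\al^\vee+kc_\al c$. Here $c_\al,d_\al\in\{1,2,3\}$ depend only on the length
of $\al$, and $c_{\al_r}=c_r$. We put $d_r=d_{\al_r}$. An inversion of $w\in W$
is a root $\beta>0$ with $w\beta<0$.

In type $A_1^{(1)}$, Theorem~\ref{thm:main} is classical and
Theorem~\ref{thm:unique} is obvious. We therefore assume $n\ge2$, except in the
proof of Theorem~\ref{thm:converse}, which does not need this.

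\subsection{Modules and polarizations}
Let $U=U_q'(\g)$ over $\Q(q)$, where $q_i=q$ for short roots. We use the
coproduct
\[
\Delta e_i=e_i\otimes t_i^{-1}+1\otimes e_i,\qquad
\Delta f_i=f_i\otimes1+t_i\otimes f_i .
\]
Modules are finite-dimensional and of type $1$.

Let $K$ be the field of real Puiseux series in $q$. It is real closed, with
$q>0$ infinitesimal. Its algebraic closure $\bar K$ is abstractly isomorphic to
$\mathbb C$ and has a valuation with $\val q=1$. We extend scalars to $K$ or
$\bar K$ when convenient. The module $M_a$ is obtained from $M$ by replacing
$e_0,f_0$ with $ae_0,a^{-1}f_0$.

Let $\psi$ be the anti-involution of $U$ which fixes the Cartan part and has
$\psi(e_i)=q_i^{-1}t_i^{-1}f_i$. It makes the dual space of $M$ into a module
$M^\psi$, and
\[
(M\otimes N)^\psi=M^\psi\otimes N^\psi,\qquad (M_a)^\psi=(M^\psi)_{1/a}.
\]
A \emph{prepolarization} is a symmetric bilinear form with
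$(Pv,v')=(v,\psi(P)v')$ for $P\in U$. It is a \emph{polarization} if it is
positive definite over $K$. If $v,v'$ are killed by $e_i$ and have
$h_i$-weight $m$, then for $0\le k\le m$
\begin{equation}\label{eq:norm}
(f_i^{(k)}v,f_i^{(k)}v')
=q_i^{k(m-k)}\genfrac{[}{]}{0pt}{}{m}{k}_{q_i}(v,v'),
\end{equation}
and the factor on the right lies in $1+q\Z[q]$. The same formula holds for the
pairing of $M$ with $M^\psi$.

\subsection{Kirillov--Reshetikhin modules}
A module has \emph{top weight} $\la$ if $\la$ has multiplicity one and all
weights lie in $\la-\sum_{j\in J}\Z_{\ge0}\al_j$. Its \emph{top factor} is the
composition factor containing this weight.

Put $p_r=q_r^{1/d_r}$, and let $W^{r,1}$ be Kashiwara's fundamental module. The
KR module $W^{r,s}$ is the submodule of
\begin{equation}\label{eq:fusion}
W^{r,1}_{p_r^{1-s}}\otimes W^{r,1}_{p_r^{3-s}}\otimes\dots\otimes
W^{r,1}_{p_r^{s-1}}
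\end{equation}
generated by the tensor product $u$ of the top vectors. We let $W^{r,0}$ be
trivial. We quote the following facts; (K1) and (K2) are reviewed
in~\cite[Section~2]{NS}.

\begin{itemize}
\item[(K1)] \cite{K02,Nak} The module $W^{r,1}$ has a polarization. Its weight
spaces of weight $\mu\in W_0\varpi_r$ are spanned by vectors $v_\mu$ such that
$f_i^{(m)}v_\mu=v_{s_i\mu}$ whenever $i\in I$ and $m=\ip{h_i}{\mu}\ge0$.
\item[(K2)] \cite{KMN2,OS} The module $W^{r,s}$ is absolutely simple with top
weight $s\varpi_r$. It has a nondegenerate prepolarization with $(u,u)=1$. This
form takes values in $\Z((q))$ on the vectors obtained from $u$ by Kashiwara
operators.
\item[(K3)] \cite{CP,H06,H10} Simple modules over $\bar K$ are classified by
Drinfeld polynomials, which multiply on taking the top factor of a tensor
product. If $M$ is simple with top weight $\la$ and $j\in J$, then
$\bigoplus_kM_{\la-k\al_j}$ is the simple
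$U_{q_j}'(\widehat{\mathfrak{sl}}_2)$-module given by the $j$-th polynomial. It
is a tensor product of evaluation modules, one for each string in the
decomposition of the roots of that polynomial into strings in general position.
In particular $\dim W^{r,s}_{s\varpi_r-k\al_r}=1$ for $0\le k\le s$.
\end{itemize}

The next lemma is a simplicity criterion of a known kind; compare
\cite{Ch,H06}. Since we need its exact range, we prove it in
Appendix~\ref{app}.

\begin{Lemma}\label{lem:simple}
Let $M=W^{r,s}_a$ and $M'=W^{r',s'}_{a'}$, where $a,a'\in\bar K^\times$ and
$|\val(a/a')|\le\val(p_rp_{r'})$. Then $M\otimes M'$ is simple unless
$M'\cong M_{p_r^{\pm2}}$.
\end{Lemma}

\subsection{Regular crystals}
A crystal is \emph{regular} if its restriction to each proper subset of $I$ is
the crystal of an integrable module. The group $W$ acts on a regular crystal
by operators $S_w$~\cite{K94}. Put
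\[
F_ib=\ft_i^{\vp_i(b)}b,\qquad E_ib=\et_i^{\ve_i(b)}b .
\]
Each of these families satisfies the braid relations, since both sides of a
relation map a component of rank two to its lowest, respectively highest,
element. Reduced words therefore define $F_w$ and $E_w$ for $w\in W$.

If $x$ is a highest weight element, then
\begin{equation}\label{eq:hw}
F_wx=S_wx,\qquad\text{and}\qquad \ve_i(F_wx)=0\ \text{ if }s_iw>w .
\end{equation}
The first statement follows from the second. For the second, choose $j$ with
$s_jw<w$, and let $w'$ be the shortest element of $\langle s_i,s_j\rangle w$. By
induction on the length, $F_{w'}x$ is killed by $\et_i$ and $\et_j$. This reduces
the claim to the familiar case of finite type.

We use Kashiwara's tensor product convention, which is opposite to that
of~\cite{SS}. With $m=\vp_i(\pi)-\ve_i(b)$ and $m^\pm=\max(\pm m,0)$, it gives
\begin{equation}\label{eq:tensor}
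\begin{aligned}
\vp_i(\pi\otimes b)&=\vp_i(b)+m^+,&
F_i(\pi\otimes b)&=\ft_i^{m^+}\pi\otimes F_ib,\\
\ve_i(\pi\otimes b)&=\ve_i(\pi)+m^-,&
E_i(\pi\otimes b)&=E_i\pi\otimes\et_i^{m^-}b .
\end{aligned}
\end{equation}
For dominant $\La$ and $\nu\in W\La$, let $u_\nu$ be the extremal element of
weight $\nu$ in the highest weight crystal $B(\La)$. Put
$\ve(b)=\sum\ve_i(b)\La_i$ and $\vp(b)=\sum\vp_i(b)\La_i$. The highest weight
elements of $B(\La)\otimes B$ are the $u_\La\otimes b$ with $\La-\ve(b)$
dominant.

\subsection{Perfect crystals}
An element $b$ is \emph{extremal} if each $S_wb$ is an end of its $i$-string for
every $i$. A finite regular crystal $B$ is \emph{simple} if it has a weight
$\la$ of multiplicity one such that all weights lie in the convex hull of $W\la$
and all extremal elements have weight in $W\la$. Simple crystals are connected,
and their tensor products are simple~\cite{AK}.

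The \emph{level} of $B$ is the minimum of $\ip{c}{\ve(b)}$, and $B_{\min}$ is
the set where it is attained.

\begin{Def}[\cite{KMN1}]\label{def:perfect}
The crystal $B$ of a finite-dimensional module is \emph{perfect of level
$\ell$} if:
\begin{enumerate}
\item $B$ has a top weight and $B\otimes B$ is connected;
\item $B$ has level $\ell$;
\item $\ve$ and $\vp$ map $B_{\min}$ bijectively onto the dominant weights of
level $\ell$.
\end{enumerate}
\end{Def}
In that case $B(\ve(b))\otimes B\cong B(\vp(b))$ for $b\in B_{\min}$
\cite[Section~4]{KMN1}.

\section{The polarization}\label{sec:pol}

From now on $\la=s\varpi_r$ and $p=p_r$. For $a\in K^\times$ put
$M(a)=W^{r,s}_a\otimes W^{r,s}_{1/a}$.

\begin{Prop}\label{prop:pol}
\begin{enumerate}
\item The prepolarization of $W^{r,s}$ is a polarization.
\item The module $M(a)$ has a polarization for $p<a<p^{-1}$.
\end{enumerate}
\end{Prop}

\begin{proof}
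Part (1) holds for $s=1$ by (K1). We assume (1) for $s$, and prove (2) for $s$
and (1) for $s+1$. Let $u'=u\otimes u$. For $P\in U\otimes K$, let $\phi_a(P)$
be the coefficient of $u'$ in $Pu'\in M(a)$. It is a Laurent polynomial in $a$.

Let $p<a<p^{-1}$. The elements $a^2p^{\pm2}$ are positive and differ from $1$,
so they are not roots of unity. By Lemma~\ref{lem:simple}, $M(a)$ and
$M(a)^\psi\cong M(1/a)$ are absolutely simple. They have the same Drinfeld
polynomials and hence are isomorphic. So $M(a)$ has a nondegenerate form with
\[
(Pu',P'u')_a=\phi_a(\psi(P)P').
\]
This is the only $\psi$-invariant form with $(u',u')_a=1$, so it is symmetric.

Let $G(a)$ be its Gram matrix in a fixed basis of $W^{r,s}\otimes W^{r,s}$.
Given $a_0$ in the interval, choose $P_1,\dots,P_N$ such that the $P_ku'$ form a
basis of $M(a_0)$. They form a basis of $M(a)$ for all but finitely many $a$. On
this cofinite set, $G(a)$ agrees with a rational function that is regular at
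$a_0$. Hence $G$ is a single rational function, regular and nondegenerate on the
whole interval. Its signature is therefore constant. (This is clear over
$\mathbb R$, and holds over every real closed field by Tarski's principle.) At
$a=1$ the form is the tensor square of a polarization. This proves (2).

It follows that $\phi_a(\psi(P)P)\ge0$ for $p<a<p^{-1}$, and by continuity also
for $a=p$. The functional $\phi_p$ depends only on the top factor of $M(p)$. The
module $W^{r,s+1}\otimes W^{r,s-1}$ is simple by Lemma~\ref{lem:simple}, and
comparison of Drinfeld polynomials shows that it is this top factor. Hence its
product prepolarization is positive semidefinite. Restricting to
$W^{r,s+1}\otimes u$, we see that the form on $W^{r,s+1}$ is positive
semidefinite. It is nondegenerate, so it is positive definite.
\end{proof}

\section{Construction of a pseudobase}\label{sec:pseudo}

\subsection{A braid group operator}
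Define $T_i$ on every module by
\begin{equation}\label{eq:Ti}
T_if_i^{(k)}v=(-1)^kq_i^{k(m-k+1)}f_i^{(m-k)}v\qquad(0\le k\le m),
\end{equation}
where $e_iv=0$ and $v$ has $h_i$-weight $m$. This is one of Lusztig's
symmetries. By \cite[5.2.2 and 5.3.4]{Lu}, it acts on a tensor product of weight
vectors by
\begin{equation}\label{eq:Ttensor}
T_i(v\otimes v')=T_iv\otimes T_iv'
+\sum_{k\ge1}\kappa_k\,e_i^kT_iv\otimes f_i^kT_iv'
\end{equation}
for some scalars $\kappa_k$. By \eqref{eq:Ti}, $T_i$ preserves every crystal
lattice. In the limit $q=0$ it acts as $\ft_i^m$ on the vectors of $h_i$-weight
$m$ that are killed by $\et_i$.

Fix a regular dominant $\eta\in V$ and a translation $\tau\in W$ which acts on
affine weights of level zero by $\mu\mapsto\mu-(\eta,\mu)\delta$. Choose a
reduced word $\tau=s_{i_l}\cdots s_{i_1}$ and put $T=T_{i_l}\cdots T_{i_1}$.
This operator preserves each weight space. The inversions
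$\beta_k=s_{i_1}\cdots s_{i_{k-1}}\al_{i_k}$ of $\tau$ are the roots
$\al+m\delta$ with $\al\in\Delta_0$ and $0\le m<(\eta,\al)$. In particular
$\bar\beta_k>0$ for all $k$.

\begin{Lemma}\label{lem:T}
\begin{enumerate}
\item On the weight space of weight $\mu$, passing from $M$ to $M_a$ multiplies
$T$ by $a^{-(\eta,\mu)}$.
\item The eigenvalues of $T$ on $(M\otimes N)_\nu$ are the products of its
eigenvalues on $M_\mu$ and $N_{\nu-\mu}$, for all $\mu$.
\item On $W^{r,s}$, the eigenvalues of $T$ in the weights $\la$ and $s_r\la$ have
valuations $0$ and $(\eta,s\al_r)\val p$, respectively.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The twist multiplies $T_0$ by $a^{-m}$ on vectors of $h_0$-weight $m$. With
$m_k=\ip{\beta_k^\vee}{\mu}$ we have $\sum_km_k\al_{i_k}=(\eta,\mu)\delta$.
Since $a_0=1$, the $m_k$ with $i_k=0$ sum to $(\eta,\mu)$.

(2) Expand $T$ by \eqref{eq:Ttensor}. Every term other than $T\otimes T$ lowers
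the weight of the first factor by a nonempty sum of the positive roots
$\bar\beta_k$. So $T$ is block triangular with diagonal $T\otimes T$.

(3) On an extremal vector of $h_i$-weight $m$, the operator $T_i$ multiplies the
norm by $q_i^{\max(0,-m)}$. For $\mu=\la$ no $m_k$ is negative. For $\mu=s_r\la$
we have $m_k<0$ exactly when $\bar\beta_k=\al_r$, and then $m_k=-s$ and
$q_{i_k}=p^{d_r}$. There are $(\eta,\al_r)/d_r$ such $k$.
\end{proof}

\begin{Lemma}\label{lem:gap}
If $\mu\ne\la$, every eigenvalue $\theta$ of $T$ on the $\mu$-weight space of
$W^{r,s}$ has positive valuation.
\end{Lemma}

\begin{proof}
In a polarized module the vectors $v$ with $\val(v,v)\ge0$ form a crystal
lattice. Indeed, for each $i$ the module is an orthogonal sum of $i$-strings, and
\eqref{eq:norm} applies to each of them. By Proposition~\ref{prop:pol}, the
eigenvalues of $T$ on $M(p^{-1/2})$ therefore have nonnegative valuation. By
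Lemma~\ref{lem:T}, one of them is $p^{-(\eta,\la-\mu)/2}\theta$ times an element
of valuation zero. Finally, $(\eta,\la-\mu)>0$.
\end{proof}

\subsection{The pseudobase}
The use of integrality in the next proof follows~\cite{KMN2}, and the choice of
a weight of maximal length follows~\cite{AK}.

\begin{Prop}\label{prop:pseudo}
The module $W^{r,s}$ has a crystal pseudobase $\tilde B$ such that
$B^{r,s}=\tilde B/\{\pm1\}$ is connected.
\end{Prop}

\begin{proof}
Work over $K$. Let $L=\{v\mid\val(v,v)\ge0\}$, and let $\bar L$ be its reduction
modulo the maximal ideal of the valuation ring. This is a Euclidean space of
dimension $\dim W^{r,s}$. By \eqref{eq:norm}, $\et_i$ and $\ft_i$ act on it as
mutually adjoint partial isometries.

Let $\tilde B$ be the set of nonzero vectors of $\bar L$ obtained from $\pm u$ by
Kashiwara operators. They have norm at most $1$, and their inner products are
integers by (K2). So $\tilde B$ consists of an orthonormal set and its negative.
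If $b$ and $\ft_ib$ lie in $\tilde B$, they have the same norm, and hence
$\et_i\ft_ib=b$. The same holds with $\et_i$ and $\ft_i$ exchanged.

We claim that the orthogonal complement $N$ of $\tilde B$ is zero. It is graded
by weights and stable under all $\et_i,\ft_i$, so its set of weights is
$W$-stable. Suppose $N\ne0$, and choose a dominant weight $\mu$ of $N$ of maximal
length. Then $\mu\ne\la$. If $\nu\in W\mu$ and $m=\ip{h_i}{\nu}\ge0$, then
$\nu+\bar\al_i$ is longer than $\mu$, so $\et_iN_\nu=0$. Thus $T_i$ acts on
$N_\nu$ as the injection $\ft_i^m:N_\nu\to N_{s_i\nu}$. As
$\ip{\beta_k^\vee}{\mu}\ge0$ for all $k$, it follows that $T$ maps $N_\mu$
injectively to itself. But $T$ is nilpotent on $\bar L_\mu$ by
Lemma~\ref{lem:gap}. This contradiction proves the claim.

So $\tilde B$ spans $\bar L$. Its elements lift to vectors defined over $\Q(q)$,
and the lifts of a basis form a basis of $L$. Hence the pseudobase is defined
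over $\Q(q)$.
\end{proof}

Both $\tilde B$ and $B^{r,s}$ are regular, by the uniqueness of crystal lattices
in finite type~\cite{K91}.

\section{Reduction to the edges of the weight polytope}\label{sec:edges}

\subsection{Definitions}
\begin{Def}
A \emph{crystal of type $(r,s)$} is a finite connected regular crystal with top
weight $\la=s\varpi_r$ which has exactly one element of weight $\la-k\al_r$ for
each $0\le k\le s$.
\end{Def}

By (K3) and Proposition~\ref{prop:pseudo}, $B^{r,s}$ is of type $(r,s)$. Let $B$
be any such crystal. For $y\in W_0$ we call $y\la$ a \emph{vertex} and
$\{y(\la-k\al_r)\mid0\le k\le s\}$ an \emph{edge}. For $\mu$ on an edge, let
$b_\mu$ be the unique element of weight $\mu$. Let $B^1$ be the set of these
elements.

\begin{Lemma}\label{lem:edge}
Let $\mu=y(\la-k\al_r)$, $i\in I$ and $\gamma=y^{-1}\bar\al_i$. If
$\gamma=\pm\al_r$, the $i$-string of $b_\mu$ runs through exactly this edge.
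Otherwise $\ve_i(b_\mu)=0$ if $\gamma>0$, and $\vp_i(b_\mu)=0$ if $\gamma<0$.
In particular $B^1$ is stable under $F_i$, and the restrictions of
$\ve_i,\vp_i,F_i$ to $B^1$ depend only on $(r,s)$.
\end{Lemma}

\begin{proof}
The weights of $B$ are $W_0$-stable. Neither $\la+\al_r$ nor
$\la-k\al_r+\gamma'$, for a positive root $\gamma'\neq\al_r$, is a weight.
\end{proof}

Identify $V$ with the affine space $\La_0+V$, on which $W$ acts with walls
$\beta^\vee=0$. A point $\zeta$ on no wall is called generic. For such a point
let $w_\zeta\in W$ be the element which makes it dominant. We identify the alcove
of $\zeta$ with $w_\zeta$. Its inversions are the roots $\beta>0$ with
$\ip{\beta^\vee}{\zeta}<0$, and they satisfy $(\bar\beta,\zeta)<0$.

A \emph{crossing} is a pair of adjacent alcoves $w<s_iw$. We call $w$ its inner
side and $\beta=w^{-1}\al_i>0$ its root. For $b\in B$ put
\[
\mu_w(b)=w^{-1}\wt(F_wb),\qquad \mu_\zeta(b)=\mu_{w_\zeta}(b).
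\]
These are weights of $B$. At a crossing we have
\begin{equation}\label{eq:jump}
\mu_{s_iw}(b)=\mu_w(b)+\ve_i(F_wb)\,\bar\beta .
\end{equation}
By Lemma~\ref{lem:edge}, if $\mu_w(b)$ lies on an edge parallel to $\bar\beta$,
then $\mu_{s_iw}(b)$ is the endpoint of that edge in the direction $\bar\beta$.
We call this the \emph{endpoint rule}.

\begin{Lemma}\label{lem:bound}
There is a constant $C$ such that
\begin{equation}\label{eq:bound}
(\mu_\zeta(b)-y\la,\zeta)\le C
\end{equation}
for all $b\in B$, all $y\in W_0$ and all generic $\zeta$.
\end{Lemma}

\begin{proof}
Apply \eqref{eq:jump} along a segment from $\zeta'$ to $\zeta$, perturbed so that
it meets one wall at a time. Each jump is a nonnegative multiple of a root which
decreases along the segment. Hence
$(\mu_\zeta(b)-\mu_{\zeta'}(b),\zeta-\zeta')\le0$. Say that a vertex $y\la$
\emph{occurs} for $b$ if it equals $\mu_{\zeta'}(b)$ for some $\zeta'$. In that
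case \eqref{eq:bound} holds for this $b$ and $y$ with some constant, because $B$
is finite. So it suffices to show that every vertex occurs for every $b$.

Suppose that $y\la$ occurs for $b$. Write
$\mu_\zeta(b)=y(\la-\sum_jk_j\al_j)$, where the integers $k_j\ge0$ are bounded.
Then \eqref{eq:bound} reads
\begin{equation}\label{eq:kj}
-\sum_{j\in J}k_j(y\al_j,\zeta)\le C .
\end{equation}
Fix $\beta>0$ with $\bar\beta=-y\al_r$. Choose a crossing on its wall at which
$-(y\al_j,\zeta)$ is very large for all $j\ne r$. There $k_j=0$ for $j\ne r$, so
$ys_r\la$ occurs by the endpoint rule. Since $s_r$ and the stabilizer of $\la$
generate $W_0$, all vertices occur for $b$.

Now let $b'$ lie on the $i$-string of $b$. Choose $\zeta$ far from all
hyperplanes $\al^\perp$ and such that $\al_i$ is an inversion of $w_\zeta$. Then
$F_{w_\zeta}b'=F_{w_\zeta}b$, and $\mu_\zeta(b)$ is a vertex by \eqref{eq:kj}. So
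one vertex, and hence every vertex, occurs for $b'$. As $\la$ occurs for $b_\la$
and $B$ is connected, the lemma follows.
\end{proof}

\subsection{Distant lines}
Call $\al\in\Delta_0$ \emph{small} at $\zeta$ if $|(\al,\zeta)|\le C$. We may
enlarge $C$ at will. We take it so large that each $\al>0$ is small on a
neighborhood of the closure of its \emph{central strip}
$0<\ip{\al^\vee}{\zeta}<c_\al$.

Let $\xi\in V$ be regular. A line $\zeta_0+\mathbb R\xi$ is \emph{distant} if it
meets one wall at a time and at most one positive root is small at each of its
points. Such lines exist for every $\xi$. Indeed, for general $\zeta_0$ the line
meets the hyperplanes $\al^\perp$ at distinct points, and it suffices to
multiply $\zeta_0$ by a large scalar and perturb it.

For generic $\zeta$, let $y_\zeta\in W_0$ be the element with
$(y_\zeta\al_j,\zeta)<0$ for all $j\in J$. Consider the segment of a distant line
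on which $\al>0$ is small. The root $\pm y_\zeta^{-1}\al$ is simple there, since
otherwise the simple roots in its support would give further small roots. So
$y_\zeta$ takes two values $y,ys_j$ on the segment, and $\al=\pm y\al_j$.

If $j=r$, we call the part of the segment inside the central strip of $\al$ a
\emph{window}. Its edge is the one joining $y\la$ and $ys_r\la$. The two
crossings at the ends of a window are \emph{boundary crossings}, and all other
crossings on the line are \emph{ordinary}. The window lies on the inner side of
both its boundary crossings, and their roots $\beta,\beta'$ satisfy
\begin{equation}\label{eq:window}
\bar\beta'=-\bar\beta,\qquad \beta^\vee+\beta'^\vee=c_rc .
\end{equation}
A distant line has finitely many windows. It has at least one, because
$y_\zeta\la$ differs at its two ends.

\begin{Prop}\label{prop:line}
Let $b\in B$ and let $\zeta$ move along a distant line. Outside the windows,
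$\mu_\zeta(b)=y_\zeta\la$. On a window, $\mu_\zeta(b)$ is constant and lies on
the edge of the window. In particular $F_wb\in B^1$ for every alcove $w$ on the
line, and $\ve_i(F_wb)=0$ at every ordinary crossing $w<s_iw$.
\end{Prop}

\begin{proof}
Take $y=y_\zeta$ in \eqref{eq:kj}. Then $k_j>0$ forces $y\al_j$ to be small, so
it happens for at most one $j$. For $j\neq r$ and $k>0$, the element
$\la-k\al_j=s_j(\la+k\al_j)$ is not a weight. Thus $\mu_\zeta(b)=y_\zeta\la$,
except on the segments where $y_\zeta\al_r$ is small. On such a segment
$\mu_\zeta(b)$ stays on the corresponding edge. By \eqref{eq:jump} it can jump
only at crossings whose root is parallel to this edge. So it is constant on the
window, and the endpoint rule gives the value $y_\zeta\la$ on either side.
\end{proof}

\subsection{Two lemmas on galleries}
A sequence $(w_k)_{k\in\Z}$ with $w_k=s_{i_k}w_{k-1}$ is a \emph{long gallery} if
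there is a regular $\xi$ such that every $\al\in\Delta_0$ with $(\al,\xi)>0$
tends to $\pm\infty$ on the alcove $w_k$ as $k\to\pm\infty$. The alcoves on a
distant line form a long gallery, and right multiplication by $W$ preserves long
galleries. Write $w^\pm=w_{\pm k}$ for a sufficiently large $k$. Then:
\begin{equation}\label{eq:ends}
\parbox{0.82\textwidth}{every inversion $\beta$ of $w^\pm$ has
$\pm(\bar\beta,\xi)<0$, and every $\al_i$ is an inversion of $w^+$ or of $w^-$.}
\end{equation}

\begin{Lemma}\label{lem:extend}
Let $Z$ be a regular crystal with a map $Z\to B$ that commutes with all $F_i$,
and let $Z^1$ be the preimage of $B^1$. Let $f$ be a function on $Z^1$ with
$f\circ F_i=f$ for all $i$. For an alcove $w$ on a distant line, the function
$z\mapsto f(F_wz)$ extends $f$ and is constant on the components of $Z$.
\end{Lemma}

\begin{proof}
It is defined by Proposition~\ref{prop:line} and clearly extends $f$. It does not
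change at a crossing, so it is the same for all $w$ on the line. By
\eqref{eq:ends} we may choose $w$ with $F_w=F_wF_i$. Hence the function is
constant on $i$-strings.
\end{proof}

\begin{Lemma}\label{lem:highest}
Let $x$ be an element of a regular crystal whose weight has positive level.
Suppose that $S_wx$ is an end of its $i$-string at each crossing $w<s_iw$ of some
long gallery. Then $x$ is $W$-conjugate to a highest weight element, and is
itself one if $\wt x$ is dominant.
\end{Lemma}

\begin{proof}
Replacing $x$ by $S_gx$ and $w_k$ by $w_kg^{-1}$, we may assume that $\wt x$ is
dominant. Then $\ve_i(S_wx)=0$ at each crossing, so $E_iS_{s_iw}x=S_wx$. Hence
$z=E_{w^{-1}}S_wx$ is the same for all $w$ in the gallery.

For such a $w$, take a reduced word $w=s_{j_l}\cdots s_{j_1}$ with inversions
$\gamma_k=s_{j_1}\cdots s_{j_{k-1}}\al_{j_k}$. Put $z_l=S_wx$ and
$z_{k-1}=E_{j_k}z_k$, so that $z_0=z$. From
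$\wt z_{k-1}=s_{j_k}\wt z_k+\vp_{j_k}(z_k)\bar\al_{j_k}$ we get
\[
\wt z-\wt x=\sum_k\vp_{j_k}(z_k)\,\bar\gamma_k .
\]
Pair this with $\xi$ for $w=w^+$ and for $w=w^-$. By \eqref{eq:ends}, all
$\vp_{j_k}(z_k)$ vanish in both cases. So $z_{k-1}=S_{j_k}z_k$ and $z=x$. Finally
$\ve_{j_1}(z)=0$, and by \eqref{eq:ends} every $i\in I$ occurs as $j_1$ for some
reduced word of $w^+$ or $w^-$.
\end{proof}

\subsection{Removing the signs}
\begin{Prop}\label{prop:signs}
The module $W^{r,s}$ has a crystal basis with crystal $B^{r,s}$.
\end{Prop}

\begin{proof}
Call a nonzero vector of \eqref{eq:fusion} \emph{positive} if it is a
combination, with nonnegative coefficients, of tensor products of the vectors
$v_\nu$ of (K1). We take $u=v_{\varpi_r}^{\otimes s}$. Let
$\mu=y(\la-k\al_r)$. The $\mu$-weight space of \eqref{eq:fusion} is spanned by
tensor products of $v_{y\varpi_r}$ and $v_{ys_r\varpi_r}$.

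We claim that $f_i^{(m)}$, with $m=\vp_i(b_\mu)$, sends positive vectors of
weight $\mu$ in $W^{r,s}$ to positive vectors. Let $\gamma$ be as in
Lemma~\ref{lem:edge}. If $\gamma=\pm\al_r$, then $f_i$ sends one of the two
vectors above to a positive multiple of the other and kills the other. Otherwise
either $m=0$, or $e_i$ kills both vectors and $f_i^{(m)}$ applies the maximal
divided power to every factor. All coefficients in the coproduct are positive, so
the claim follows from (K1).

The vectors $f_r^{(k)}u$ are positive. By the claim and induction on the length
of $y$, each weight space of $W^{r,s}$ on an edge is spanned by a positive
vector. For $b\in\tilde B$ with weight on an edge, put $\sigma(b)=1$ if $b$ has a
positive lift and $\sigma(b)=-1$ otherwise. Then $\sigma(-b)=-\sigma(b)$. A lift
of $b$ has the form $f_i^{(j)}v$ with $e_iv=0$, and on it $\ft_i^m$ is a positive
multiple of $f_i^{(m)}$. So $\sigma\circ F_i=\sigma$.

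By Lemma~\ref{lem:extend}, $\sigma$ extends to an odd function
$\tilde B\to\{\pm1\}$ which is constant on components. The set $\sigma^{-1}(1)$
is a crystal basis.
\end{proof}

\section{Perfectness of $B^{r,s}$}\label{sec:perfect}

\subsection{Overview}
Let $B=B^{r,s}$. If $b$ is extremal, then $F_wb$ is $W$-conjugate to $b$, so
$\wt b$ is a vertex by Proposition~\ref{prop:line}. Thus $B$ is simple, which
gives part (1) of Definition~\ref{def:perfect}. Section~\ref{sec:level} bounds
the level from below. Sections~\ref{sec:sur} and~\ref{sec:inj} prove parts (2)
and (3) when $c_r$ divides $s$, and section~\ref{sec:non} treats the other
values of $s$. Together with Propositions~\ref{prop:pol} and~\ref{prop:signs},
this proves Theorem~\ref{thm:main}.

\subsection{A lower bound for the level}\label{sec:level}
\begin{Lemma}\label{lem:level}
For all $b\in B$ we have $c_r\ip{c}{\ve(b)}\ge s$.
\end{Lemma}

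\begin{proof}
The element $x=u_{\ve(b)}\otimes b$ is a highest weight element of weight
$\vp(b)$. At a crossing with root $\beta$, \eqref{eq:hw} and \eqref{eq:tensor}
give
\begin{equation}\label{eq:ineq}
\vp_i(F_wb)\le\vp_i(F_wx)=\ip{\beta^\vee}{\vp(b)} .
\end{equation}
Add these inequalities for the two boundary crossings of a window. By
Proposition~\ref{prop:line}, the left sides count the steps from one point of an
edge to its two endpoints, so they sum to $s$. By \eqref{eq:window}, the right
sides sum to $c_r\ip{c}{\vp(b)}=c_r\ip{c}{\ve(b)}$.
\end{proof}

\subsection{Surjectivity}\label{sec:sur}
In this subsection and the next, $s=c_r\ell$ and $\La$ is dominant of level
$\ell$. On weights of level $\ell$, a product of reflections in adjacent walls
orthogonal to $\al\in W_0\al_r$ is the translation by $\pm s\al$. So $W$ contains
the translations by all differences of vertices, and
\begin{equation}\label{eq:orbit}
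W\La+\mu=W(\La+\la)\qquad\text{for every vertex }\mu .
\end{equation}
Let $\La'$ be the dominant weight in this orbit. By \eqref{eq:orbit}, the map
$\La\mapsto\La'$ is injective, so it permutes the dominant weights of level
$\ell$.

\begin{Prop}\label{prop:sur}
There is $b\in B$ with $\ve(b)=\La$ and $\vp(b)=\La'$. Moreover, for each vertex
$\mu_0$, the element $u_\La\otimes b_{\mu_0}$ is $W$-conjugate to a highest
weight element.
\end{Prop}

\begin{proof}
Take a distant line of any direction $\xi$, with $C$ large compared with $\La'$
and $\la$. We attach a weight $\mu$ to each alcove on the line. Outside the
windows let $\mu=y_\zeta\la$. On a window with roots $\beta,\beta'$, let
$\mu_\beta$ be the endpoint of its edge in the direction $\bar\beta$, and put
\[
\mu=\mu_\beta-m\bar\beta,\qquad m=\ip{\beta'^\vee}{\La'} .
\]
Since $\ip{\beta^\vee+\beta'^\vee}{\La'}=s$, this point lies on the edge, and its
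definition is symmetric in $\beta$ and $\beta'$.

Put $\nu=\La'-\mu$. On a window we have $\ip{\beta^\vee}{\nu}=m$ and
$s_\beta\nu=\La'-\mu_\beta$. So \eqref{eq:orbit} shows that $\nu\in W\La$ for
every alcove $w$ on the line. Define
\[
x_w=u_{w\nu}\otimes b_{w\mu}\in B(\La)\otimes B .
\]
This element has weight $w\La'$. We claim that $\ve_i(x_w)=0$ and
$F_ix_w=x_{s_iw}$ at each crossing $w<s_iw$ on the line. Let $\beta$ be its root.

At a boundary crossing we have $\ve_i(u_{w\nu})=0$ and
$\vp_i(u_{w\nu})=m=\ve_i(b_{w\mu})$. So $\ve_i(x_w)=0$, and $F_i$ acts on the
second factor only. The result is $x_{s_iw}$, by the endpoint rule and the
identity $s_iws_\beta\nu=w\nu$.

At an ordinary crossing $\mu$ and $\nu$ do not change. It suffices to show that
$\ve_i(b_{w\mu})=0$ and $\ip{\beta^\vee}{\nu}\ge0$. There are three cases.
\begin{enumerate}
\item The root $\bar\beta$ is not small at the crossing. Then
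$y_\zeta^{-1}\bar\beta$ is positive, and differs from $\al_r$ if we are in a
window. So $\ve_i(b_{w\mu})=0$ by Lemma~\ref{lem:edge}. Also
$\beta^\vee=\bar\beta^\vee+kc$ with $k$ large, which gives
$\ip{\beta^\vee}{\nu}\ge0$.
\item The root $\bar\beta=\pm y_\zeta\al_j$ is small and $j\ne r$. Then $\mu$ is
a vertex orthogonal to $\bar\beta$. So $\ve_i(b_{w\mu})=0$ and
$\ip{\beta^\vee}{\nu}=\ip{\beta^\vee}{\La'}\ge0$.
\item The root $\bar\beta=y_\zeta\al_r$ is small. Then $\mu$ is a vertex with
$\ip{\beta^\vee}{\mu}=s$, so $\ve_i(b_{w\mu})=0$. As the crossing is ordinary,
$\beta^\vee-c_rc$ is a positive coroot. Hence $\ip{\beta^\vee}{\La'}\ge s$ and
$\ip{\beta^\vee}{\nu}\ge0$.
\end{enumerate}
This proves the claim. It follows that $x_w=S_wx$ for a single element $x$ of
weight $\La'$. By Lemma~\ref{lem:highest}, $x$ is a highest weight element, say
$x=u_\La\otimes b$. Lemma~\ref{lem:level} forces $\ve(b)=\La$, and then
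$\vp(b)=\La'$.

For the last statement, choose $g\in W$ with $g\La'=\La+\mu_0$. Choose $\xi$ so
that $\mu=g^{-1}\mu_0$ at $w^+$, and put $w=w^+g^{-1}$. Then
$x_{w^+}=u_{w\La}\otimes b_{w\mu_0}$. If $w^+$ is far enough along the line,
every inversion $\beta$ of $w$ has $(\bar\beta,g\xi)<0$, and hence
$\ip{\beta^\vee}{\mu_0}\ge0$. By \eqref{eq:tensor}, $S_w$ then acts on
$u_\La\otimes b_{\mu_0}$ factor by factor. So
$x_{w^+}=S_w(u_\La\otimes b_{\mu_0})$.
\end{proof}

\subsection{Injectivity}\label{sec:inj}
\begin{Prop}
There is only one $b\in B$ with $\ve(b)=\La$.
\end{Prop}

\begin{proof}
Let $\ve(b)=\La$ and $x=u_\La\otimes b$. Let $w_k=s_{i_k}w_{k-1}$ be the alcoves
on a distant line, and write $S_{w_k}x=\pi_k\otimes F_{w_k}b$. At an ordinary
crossing, Proposition~\ref{prop:line}, \eqref{eq:hw} and \eqref{eq:tensor} show
that $\pi_{k-1}$ and $\pi_k$ are the two ends of an $i_k$-string. At a boundary
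crossing \eqref{eq:ineq} is an equality, since $s=c_r\ell$. There
\eqref{eq:tensor} gives $\pi_k=\pi_{k-1}$.

Form a new gallery which agrees with $(w_k)$ for $k\ll0$ and omits the letters
$i_k$ of the boundary crossings. Omitting one letter multiplies the later terms
on the right by a reflection. For $k\gg0$ the total effect is to replace $w_k$ by
$w_kg$, where $g$ is the product of the elements $s_{\beta'}s_\beta$ over all
windows. By \eqref{eq:window}, $g$ is a translation. So the new gallery is long,
and Lemma~\ref{lem:highest} shows that every $\pi_k$ is $W$-conjugate to $u_\La$.

Let $w=w^+$. The vertex $\mu=\mu_w(b)$ does not depend on $b$. We have shown that
$S_wx=u_{w\nu}\otimes b_{w\mu}$ for some $\nu\in W\La$. The weight
$\wt x=\nu+\mu$ is dominant, so it equals $\La'$ by \eqref{eq:orbit}. Hence
$\nu=\La'-\mu$, and this determines $x$.
\end{proof}

Thus $\ve$ is a bijection from $B_{\min}$ to the dominant weights of level
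$\ell$. So is $\vp$, because $\La\mapsto\La'$ is a permutation. Hence
$B^{r,c_r\ell}$ is perfect of level $\ell$.

\subsection{The nonperfect case}\label{sec:non}
Suppose that $c_r$ does not divide $s$. Put $\ell=\lceil s/c_r\rceil$ and
$k=c_r\ell-s>0$. Then $\g$ is of type $B_n^{(1)}$, $C_n^{(1)}$, $F_4^{(1)}$ or
$G_2^{(1)}$, and $\al_r$ is short. In each of these types there is a short simple
root $\al_j$ with $a_j^\vee=1<a_j$.

\begin{Prop}
At least two elements $b\in B$ have $\ve(b)=\ell\La_j$. Hence $B$ has level
$\ell$ and is not perfect.
\end{Prop}

\begin{proof}
Let $Z=B(\ell\La_j)\otimes B$ and $Z^1=B(\ell\La_j)\otimes B^1$. By
Lemma~\ref{lem:level}, it suffices to find two highest weight elements in $Z$.

Kashiwara's similarity map $B(\ell\La_j)\to B(c_r\ell\La_j)$ multiplies $\ve_i$
and $\vp_i$ by $c_r$ and carries $\ft_i$ to $\ft_i^{c_r}$~\cite{K96}. Tensor it
with the map $b_\mu\mapsto b_{c_r\mu}$. Since $B^{r,c_rs}$ is perfect of level
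$s$, we obtain
\begin{align*}
\Sigma:Z^1\to B(c_r\ell\La_j)\otimes B^{r,c_rs}
&\subset B(k\La_j)\otimes B(s\La_j)\otimes B^{r,c_rs}\\
&\cong B(k\La_j)\otimes B(\La')=:X
\end{align*}
for some dominant $\La'$ of level $s$. By Lemma~\ref{lem:edge} and
\eqref{eq:tensor}, $\Sigma$ commutes with $F_i$ and multiplies $\vp_i$ by $c_r$.

We first show that each component of $Z$ which meets $u_{\ell\La_j}\otimes B$
contains a highest weight element. Affine weights give a function $D:X\to\Z$
with $D(\ft_ix)=D(x)-\delta_{i0}$. Make $Z\times\Z$ a regular crystal by
$\ft_i(z,m)=(\ft_iz,m-\delta_{i0})$. The function $D(\Sigma z)-c_rm$ on
$Z^1\times\Z$ is invariant under all $F_i$. Its extension by
Lemma~\ref{lem:extend} separates $(z,m)$ from $(z,m')$ for $m\ne m'$. So $Z$ has
no cycle of raising operators, as such a cycle would have to involve $\et_0$.
The finite set $u_{\ell\La_j}\otimes B$ is stable under raising operators, so
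each of its elements can be raised to a highest weight element.

We next find two such components. As $\al_j\in W_0\al_r$, there are
$\mu,\mu'\in W_0\varpi_r$ with $\mu-\mu'=\al_j$. Let $W'$ be generated by the
$s_i$ with $i\ne j$. Since $a_j>1$, we have
$\al_j\notin\sum_{i\ne j}\Z\bar\al_i$, and so $\mu'\notin W'\mu$. By
Proposition~\ref{prop:sur},
\[
\Sigma(u_{\ell\La_j}\otimes b_{s\mu})=u_{k\La_j}\otimes u_\nu,
\qquad \nu=s\La_j+c_rs\mu .
\]
Realize $B(\La')$ by Lakshmibai--Seshadri paths~\cite{Li}, so that $u_\nu$ is the
straight path of direction $\nu$. The operator $\et_i$ changes the initial
direction of a path $\pi$ only if $\ve_i(\pi)=1$, and then it applies $s_i$ to
this direction. On the other hand, $\et_j(u_{k\La_j}\otimes\pi)\ne0$ requires
$\ve_j(\pi)>k\ge1$. So the path in the highest weight element above
$u_{k\La_j}\otimes u_\nu$ has initial direction in $W'\nu$.

Each component of $X$ has only one highest weight element. Hence $\mu$ and $\mu'$
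lead to different components of $X$. Apply Lemma~\ref{lem:extend} to the function
which sends $z\in Z^1$ to the component of $\Sigma z$. It shows that
$u_{\ell\La_j}\otimes b_{s\mu}$ and $u_{\ell\La_j}\otimes b_{s\mu'}$ lie in
different components of $Z$.
\end{proof}

\subsection{Uniqueness}
A crystal as in Theorem~\ref{thm:unique} is of type $(r,s)$. So that theorem is a
special case of the following statement.

\begin{Prop}
Any two crystals $B,B'$ of type $(r,s)$ are isomorphic.
\end{Prop}

\begin{proof}
Fix a line which is distant for both crystals, and fix $w^\pm$ on it. For a
reduced word $s_{i_l}\cdots s_{i_1}$ of $w^+$ or $w^-$, call the sequence
$\wt(F_{i_k}\cdots F_{i_1}b)$, $0\le k\le l$, a \emph{record} of $b$. Any one
record determines $b$: the element $F_{w^\pm}b$ lies in $B^1$ and so is
determined by its weight, and the record tells how often to apply each
$\et_{i_k}$ to return to $b$.

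We claim that for each $b\in B$ there is $b'\in B'$ with the same records for all
these words. Choose $\La\neq0$ such that $x=u_\La\otimes b$ is a highest weight
element. For $w$ on the line, write $S_wx=\pi_w\otimes F_wb$. Let
$x'_w\in B(\La)\otimes B'$ be obtained by replacing $F_wb$ with the element of
$B'$ of the same weight. By Lemma~\ref{lem:edge} and \eqref{eq:tensor}, we have
$\ve_i(x'_w)=0$ and $F_ix'_w=x'_{s_iw}$ at every crossing. So
Lemma~\ref{lem:highest} gives a highest weight element $x'=u_\La\otimes b'$ with
$S_wx'=x'_w$ and $\wt x'=\wt x$.

By \eqref{eq:hw}, for a reduced word of $w=w^\pm$ we have
\[
F_{i_k}\cdots F_{i_1}x=E_{i_{k+1}}\cdots E_{i_l}S_wx .
\]
This element has weight $s_{i_k}\cdots s_{i_1}\wt x$. By \eqref{eq:tensor}, its
first factor is $E_{i_{k+1}}\cdots E_{i_l}\pi_w$ and its second factor is
$F_{i_k}\cdots F_{i_1}b$. The weight and the first factor are the same for $x'$.
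Hence the second factors have equal weights, which proves the claim.

By symmetry, $b\mapsto b'$ is a weight preserving bijection. Suppose that
$b_1,b_2$ lie on the same $i$-string. By \eqref{eq:ends}, one of our words has
$i_1=i$. For this word $F_ib_1'$ and $F_ib_2'$ have the same record, so they are
equal. Thus the bijection and its inverse preserve $i$-strings as well as
weights, and it is an isomorphism of crystals.
\end{proof}

\section{Modules with a crystal lattice}\label{sec:converse}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Work over $\bar K$, and let $\nu$ be the top weight of $M$. Decompose the roots
of each Drinfeld polynomial of $M$ into strings in general position. This
exhibits $M$ as the top factor of a product
$N=\bigotimes_jW^{r_j,s_j}_{a_j}$. By (K3), the weights $\nu-k\al_i$ with
$i\in J$ have the same multiplicities in $M$ and $N$. So $T$ has the same
eigenvalues on $M$ and $N$ in these weights. The same is true for $M^\psi$ and
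$N^\psi=\bigotimes_jW^{r_j,s_j}_{1/a_j}$.

By \eqref{eq:norm}, the dual of a crystal lattice of $M$ is a crystal lattice of
$M^\psi$. So all eigenvalues of $T$ on $M$ and $M^\psi$ have nonnegative
valuation. By Lemma~\ref{lem:T}, the two eigenvalues in weight $\nu$ have
opposite valuations, which must therefore be zero. The same lemma then gives
eigenvalues in weight $\nu-s_j\al_{r_j}$ of valuations
\[
(\eta,s_j\al_{r_j})\val(p_{r_j}a_j)\ \text{ on }M,\qquad
(\eta,s_j\al_{r_j})\val(p_{r_j}/a_j)\ \text{ on }M^\psi .
\]
Hence $|\val a_j|\le\val p_{r_j}$ for all $j$.

Lemma~\ref{lem:simple} now applies to each pair of factors of $N$, and general
position excludes its exceptional case. A tensor product of simple modules is
simple if the product of any two of its factors is simple~\cite{H10s}. So $N$ is
simple and $M\cong N$.
\end{proof}

\section{Discussion}\label{sec:disc}

Several questions remain. We have not shown that $W^{r,s}$ has a global basis, as
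expected in~\cite{K05}. The one-dimensional sums of~\cite{HKOTT} are now defined
in all exceptional types, but we have not proved that they equal the fermionic
formulas. Theorem~\ref{thm:converse} does not decide which spectral parameters
give a tensor product with a crystal basis. Finally,
Theorems~\ref{thm:unique} and~\ref{thm:converse} are not proved here for
$A_{2n}^{(2)}$, where the weights on an edge can have higher multiplicity.

\appendix
\section{Proof of Lemma~\ref{lem:simple}}\label{app}

We use $q$-characters, indexed so that $Y_{i,a}$ is the highest monomial of
$W^{i,1}_a$. Thus $Y_{i,a}$ depends only on $i$ and $a^{d_i}$. Call $\val a$ the
\emph{position} of $Y_{i,a}$. We need the following facts.
\begin{enumerate}
\item The $q$-character is multiplicative, and a module whose $q$-character has
only one dominant monomial, counted with multiplicity, is
simple~\cite{H06,H10}.
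\item The root monomials have the form
$A_{i,a}=Y_{i,ap_i}Y_{i,a/p_i}\prod Y_{j,b}^{-1}$, where each factor in the
product has $j\ne i$ and $|\val(b/a)|<\val p_i$.
\item If $m$ is the highest monomial of $W^{r,s}_a$, then each other monomial is
$mA_{r,ap_r^s}^{-1}$ times a product of factors $A_{i,b}^{-1}$; see
\cite[Section~4]{H06} and, for twisted types, \cite{H10}.
\item A product $W^{i_1,1}_{b_1}\otimes\dots\otimes W^{i_k,1}_{b_k}$ with
$\val b_1\ge\dots\ge\val b_k$ is generated by its top
vector~\cite[Section~9]{K02}. We call such a product \emph{ordered}.
\end{enumerate}
Fact (2) is the usual formula for $A_{i,a}$, provided that our indexing does not
shift the positions at adjacent nodes against each other. To check this, note
that by the $T$-system $W^{i,1}_{p_i}\otimes W^{i,1}_{1/p_i}$ has a unique
composition factor of top weight $2\varpi_i-\al_i$, with highest monomial
$Y_{i,p_i}Y_{i,1/p_i}A_{i,1}^{-1}$. By uniqueness this factor is isomorphic to its
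$\psi$-dual. So its positions at each node are centered at $0$, as required.

Following Frenkel and Mukhin~\cite{FM}, with a slight change, call a monomial
\emph{right-negative} if some variable of maximal position in it has a negative
exponent. Such a monomial is not dominant. By (2), it stays right-negative when
multiplied by any $A_{i,b}^{-1}$.

Let $m,m'$ be the highest monomials of $M,M'$. Their maximal positions are
$R=\val(ap_r^{s-1})$ and $R'=\val(a'p_{r'}^{s'-1})$. We claim that if
\begin{equation}\label{eq:claim}
R'\le R+2\val p_r\qquad\text{and}\qquad
Y_{r,ap_r^{s+1}}\ne Y_{r',a'p_{r'}^{s'-1}},
\end{equation}
then $M\otimes M'$ is a quotient of an ordered product with highest monomial
$mm'$. By (4), this conclusion holds whenever $M\otimes M'$ is simple. In
particular it holds for $s=0$, and we use induction on $s$.

Suppose first that $R\le R'$. Then $mm'A_{r,ap_r^s}^{-1}$ is right-negative by
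\eqref{eq:claim}. The monomial $mm'A_{r',a'p_{r'}^{s'}}^{-1}$ is right-negative
as well. By (3) and (1), $M\otimes M'$ is simple.

Suppose next that $R>R'$. By induction, $W^{r,s-1}_{a/p_r}\otimes M'$ is a
quotient of an ordered product, and all positions in this product are less than
$R$. By (4), $M$ is a quotient of
$W^{r,1}_{ap_r^{s-1}}\otimes W^{r,s-1}_{a/p_r}$. Placing $W^{r,1}_{ap_r^{s-1}}$
in front of the ordered product proves the claim.

Now let $M,M'$ be as in the lemma, with $M'\not\cong M_{p_r^{\pm2}}$. The
Grothendieck ring is commutative, so we may exchange $M$ and $M'$ and assume that
$s\val p_r\ge s'\val p_{r'}$. Then
\[
R'-R-2\val p_r
=\bigl(\val(a'/a)-\val(p_rp_{r'})\bigr)+\bigl(s'\val p_{r'}-s\val p_r\bigr),
\]
and both brackets are at most $0$. If the two variables in \eqref{eq:claim} were
equal, then both brackets would vanish and $r=r'$. This would give $s=s'$ and
$M'\cong M_{p_r^2}$, which is excluded. So \eqref{eq:claim} holds, and
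$M\otimes M'$ is generated by its top vector.

The same argument applies to
$(M\otimes M')^\psi=W^{r,s}_{1/a}\otimes W^{r',s'}_{1/a'}$. A proper submodule of
$M\otimes M'$ does not contain the top vector. Its annihilator therefore contains
the top vector of the dual, and so is the whole dual. Hence the submodule is
zero. \qed

\end{document}
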